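\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\emp}{\varnothing}
\newcommand{\bd}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\nc}{nc}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{On the Joint Distribution of the Eigenvalues of Non-Hermitian Random Matrices with Independent Entries}
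\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotics, in total variation, of the joint law of all $n$ eigenvalues of a complex random matrix with independent identically distributed entries. The entries have a smooth density, which may be arbitrarily far from Gaussian. The joint density of the eigenvalues is that of the Complex Ginibre Ensemble times an explicit factor, which depends on the entries only through their fourth absolute moment. If this moment is the same for two entry laws, then the two spectra are at total variation distance $O(n^{-1/2})$, and this rate is sharp. The corresponding statement for the matrix up to unitary conjugation is false.
\end{abstract}

\section{Introduction}

The theory of non-Hermitian random matrices grew out of one exact formula, Ginibre's joint density for the eigenvalues of a Gaussian matrix \cite{Gi}. No such formula is known for general independent entries. Each property of the spectrum has therefore been carried over from the Gaussian case by its own argument. Here we obtain an asymptotic formula for the joint density itself.

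We consider the matrices
\begin{equation}\label{ens}
M_n=\frac1{\sqrt n}X=\frac1{\sqrt n}(x_{pq})_{p,q=1}^n ,
\end{equation}
whose entries are independent copies of a complex random variable $x$ with
\begin{equation}\label{mom}
\E\{x\}=\E\{x^2\}=0,\qquad \E\{|x|^2\}=1 .
\end{equation}
Put $\kappa=\E\{|x|^4\}-2$. Let $\lambda=(\lambda_1,\dots,\lambda_n)$ be the eigenvalues of $M_n$ in uniformly random order. For Gaussian $x$ (the Ginibre ensemble) we have $\kappa=0$, and $\lambda$ has the density
\[
\spp_n^G(\lambda)=\frac{n^{n(n+1)/2}}{\pi^n\prod_{j=1}^n j!}\prod_{j<k}|\lambda_j-\lambda_k|^2\,e^{-n\sum_j|\lambda_j|^2}.
\]

The first result for general entries was the circular law, proved in its final form by Tao and Vu \cite{TV10}. The same authors proved universality of the local correlation functions when four moments agree with the Gaussian ones \cite{TV15}. The matching condition was removed by Cipolloni, Erd\H{o}s and Schr\"oder at the edge \cite{CES1} and by Maltsev and Osman in the bulk \cite{MO}; see also \cite{DY}. Hyperuniformity of the eigenvalues was established recently in \cite{CEK}.

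Some finer statistics do feel the law of the entries. Afanasiev \cite{Af} showed that the normalized correlation function of $m$ squared moduli of the characteristic polynomial near a bulk point $z_0$ differs from the Gaussian one by the factor $\exp\{\frac{m^2-m}2(1-|z_0|^2)^2\kappa\}$. Again $\kappa$ is the only parameter in the central limit theorem for smooth linear statistics \cite{CES2}, which extends the Gaussian result of \cite{RV}. The same is true for fractional moments of the characteristic polynomial and for its multiplicative chaos limit \cite{CL}. Each of these results concerns a particular family of statistics. Together they suggest that the spectrum as a whole remembers nothing about the entries except $\kappa$. We prove this in the sense of total variation.

Some regularity is needed, since a discrete $x$ gives a discrete spectrum law. We call $x$ \emph{admissible} if it satisfies \eqref{mom} and has a density $e^{-V}$ such that
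\begin{equation}\label{adm}
V\in C^\infty(\C),\quad\text{each derivative of $V$ grows at most polynomially},\quad
\liminf_{|x|\to\infty}\frac{\partial V}{\partial|x|}>0 .
\end{equation}
For example, any bounded variable satisfying \eqref{mom} becomes admissible after adding an arbitrarily small independent Gaussian and normalizing the variance. Note that $\kappa>-1$. Set
\[
L_1=\sum_j|\lambda_j|^2-\frac{n+1}2,\qquad L_2=\sum_j|\lambda_j|^4-\frac{(n+1)(n+2)}{3n},
\]
\begin{equation}\label{gdef}
\sg_\kappa=\sqrt{\frac2{2+\kappa}}\;
\exp\Big\{L_1^2-\frac{2}{2+\kappa}\Big(L_1+\frac\kappa6\Big)^2+\frac\kappa6(3L_2-4L_1)-\frac{\kappa^2}{72}\Big\}.
\end{equation}

\begin{thm}\label{th1}
Let $x$ be admissible, and let $\spp_n$ be the joint density of the eigenvalues of \eqref{ens}.
\begin{enumerate}[label=(\roman*)]
\item We have
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\int_{\C^n}\big|\spp_n-\min\{\sg_\kappa,K\}\,\spp_n^G\big|=0 .
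\]
\item If $\tilde\spp_n$ corresponds to another admissible law with the same $\kappa$, then
\[
\int_{\C^n}|\spp_n-\tilde\spp_n|\le Cn^{-1/2},
\]
where $C$ depends only on the two laws. In particular, this holds with $\tilde\spp_n=\spp_n^G$ if $\E\{|x|^4\}=2$.
\end{enumerate}
\end{thm}

\begin{rem}
The truncation at $K$ only removes atypical values of $L_1,L_2$, where $\sg_\kappa$ may fail to be integrable. The rate in (ii) is sharp whenever some third moments of the two laws differ. Indeed, $\sum_j\lambda_j=n^{-1/2}\sum_px_{pp}$, and the two characteristic functions of this sum then differ at order $n^{-1/2}$.
\end{rem}

\begin{rem}
By (i), the laws $\spp_n$ and $\spp_n^G$ are mutually contiguous. Thus every property of the Ginibre spectrum that holds with probability tending to one holds for every admissible law. If a statistic converges in law jointly with $(L_1,L_2)$ in the Ginibre ensemble, then it converges for every admissible law, and the limit is reweighted by $\sg_\kappa$. For $\kappa=0$ every distributional limit theorem carries over unchanged, for instance the Gumbel law for the largest gap \cite{Mo}. On the other hand, the theorem does not cover discrete entries or very rare events, so it does not contain the results of \cite{Af,CL,MO}.
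\end{rem}

One might expect Theorem \ref{th1} to reflect a closeness of $X$ to the Ginibre matrix up to unitary conjugation. In general it does not.

\begin{thm}\label{th2}
There are an admissible law and sets $\mathcal E_n$ of matrices, invariant under unitary conjugation, such that the probability of $\{X\in\mathcal E_n\}$ tends to $1$ for this law and to $0$ for the Ginibre ensemble.
\end{thm}

So the proof has to use the invariance of the spectrum under non-unitary similarities. We join two entry laws by a path and simplify the logarithmic derivative of the matrix density by integrating by parts along vector fields $[B,X]$. One step replaces a term by a more complicated one and multiplies its size by a constant. This constant is large when $x$ is far from Gaussian. The main point (Lemma \ref{lem:small}) is that a suitable non-unitary step contributes an additional factor as small as we like, so that the iteration converges.

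Several ingredients are borrowed. Integration by parts along symmetries is the method of Schwinger--Dyson equations and transport, as in \cite{CGM,GS}. Writing a centered function as a divergence is the basic device of Stein's method. Expansions indexed by graphs go back to Hoeffding and were developed in \cite{Ja}; see \cite{Ma} for matrices. Lemma \ref{lem:tr} is a version of a classical moment computation, cf.\ \cite{AZ}. Lemma \ref{lem:small} uses Voiculescu's free difference quotient \cite{Vo}. Comparisons with Gaussian ensembles in total variation or by low-degree polynomials appear in other settings in \cite{BG,KMW}.

In Section \ref{sec:rep} we derive a representation for the derivative of the law along the path. Section \ref{sec:branch} shows that the large term in this representation is invisible to the eigenvalues. Section \ref{sec:as} contains the asymptotic analysis, first for Gaussian and then for general entries.

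\subsection{Notations}

We write $X^1=X$, $X^2=X^*$ and $\bar c=3-c$. The entries $X^c_{pq}$ are the \emph{coordinates} $x_{pq},\bar x_{pq}$, and $\partial^c_{pq}$ is the Wirtinger derivative in $X^c_{pq}$. Put
\[
S^{\bar c}_{qp}=\partial^c_{pq}\sum_{j,k}V(x_{jk}),\qquad Y^c=S^c-X^c,\qquad \delta^c_{pq}=S^{\bar c}_{qp}-\partial^c_{pq}.
\]
The operators $\delta^c_{pq}$ commute, and $\E\{\phi\,\partial^c_{pq}F\}=\E\{F\,\delta^c_{pq}\phi\}$. By \eqref{mom}, the entries of $Y^c$ are centered and orthogonal to all coordinates. Also
\begin{equation}\label{cov}
\E\{X^c_{pq}X^{c'}_{qp}\}=\one_{c'=\bar c},\qquad \E\{X^c_{pq}X^{c'}_{pq}\}=0\qquad(p\ne q).
\end{equation}

A function of $X$ is \emph{regular} if it is a finite sum of products of smooth functions of single entries, all of whose derivatives grow at most polynomially. A family of regular functions is \emph{bounded} if the numbers of terms and factors and the polynomial bounds are uniform.

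A \emph{block} is a set $\{p,q\}$; it is an \emph{edge} if $p\ne q$ and a \emph{loop} if $p=q$. It carries the entries $x_{pq},x_{qp}$. A \emph{graph} is a set of blocks. The \emph{degree} of a vertex is the number of blocks containing it. A \emph{leaf} is a vertex of degree one whose block is an edge. A \emph{branch vertex} has degree at least three. A \emph{label} on a graph $H$ is a regular function of the entries of its blocks which has mean zero in each block separately. Every regular function has an orthogonal decomposition $Z=\sum_HZ_H$ into labels.

For a label $\psi$ on a graph with vertex set $\{1,\dots,v\}$, the corresponding \emph{diagram} is
\[
n^{-v/2}\sum_\iota\psi\big((x_{\iota(p)\iota(q)})_{p,q}\big),
\]
where $\iota$ runs over injections into $\{1,\dots,n\}$. Let $\cZ$ be the class of sums of boundedly many diagrams with bounded $v\ge0$ and labels in a bounded family. The labels may depend on $n$ and on the parameter $s$ introduced below. By orthogonality, elements of $\cZ$ are bounded in $L^2$. Let $\cZ_b$ consist of the sums in which each graph has at least $b$ branch vertices.

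An \emph{array} is an $n\times n$ matrix $A$ of regular functions, and $\delta^cA=\sum_{p,q}\delta^c_{pq}A_{pq}$. A component $A_{pq,H}$ has \emph{roots} $p,q$, which may coincide or have degree zero in $H$. Its \emph{order} is the number of vertices, roots included. \emph{Diagram arrays} are defined like elements of $\cZ$: the roots are among the $v$ vertices, and each term is placed in the entry given by the images of the roots. If $A$ is a diagram array, then $\delta^cA\in\cZ$.

The constants $C$ never depend on $n$ or $s$.

\section{Representation for the derivative of the law}\label{sec:rep}

We begin with the interpolation.

\begin{lem}\label{lem:path}
Any two admissible laws can be joined by a piecewise $C^1$ path $e^{-V_s}$, $s\in[0,1]$, of admissible laws such that \eqref{adm} holds uniformly in $s$, and $V_s$, $\partial_sV_s$ form a bounded family. If the two laws have the same $\kappa$, then $\kappa_s$ is constant.
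\end{lem}

\begin{proof}
Let $\chi$ be a smooth compactly supported cutoff equal to $1$ on a large disc. Replace $V$ by $V+s(1-\chi)(|x|^2-V)$. If the disc is large enough, the moments of orders $0,\dots,4$ change arbitrarily little. Restore them by adding to the density a small linear combination of fixed smooth functions supported in the unit disc and dual to the monomials of degree at most $4$. This joins each law, with constant moments up to order $4$, to a law whose density is $e^{-|x|^2}$ outside a compact set. Join the two resulting densities by a straight segment.
\end{proof}

Fix such a path. From now on $\E=\E_s$, and $S,Y,\delta$ refer to $V_s$. For functions $\Phi$ of polynomial growth,
\begin{equation}\label{der}
\frac d{ds}\E_s\{\Phi\}=\E_s\{\Phi\Psi\},\qquad \Psi=-\sum_{p,q}\partial_sV_s(x_{pq}),
\end{equation}
and $n^{-1}\Psi\in\cZ$.

For a word $w=X^{c_1}\cdots X^{c_\ell}$, let $\nc(w)$ be the number of non-crossing pairings of its positions in which every pair joins $X^1$ to $X^2$. Put $t_w=n^{-\ell/2}\tr w-n\nc(w)$. A \emph{trace polynomial} is a polynomial in finitely many $t_w$. Set
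\[
\eta_1=t_{XX^*},\qquad \eta_2=t_{XX^*XX^*}-4t_{XX^*},
\]
\[
\Lambda_\kappa=\frac1{\sqrt{1+\kappa}}\exp\Big\{\frac{\kappa\eta_1^2}{2(1+\kappa)}+\frac{\kappa\eta_2}2-\frac{\kappa^2}4\Big\},\qquad r_s=\partial_s\log\Lambda_{\kappa_s}.
\]

\begin{prop}\label{pr:rep}
For every $b\ge3$ there are an array $B$ and $\cD\in\cZ_b$ such that
\[
\Big\|\Psi-r_s-\sum_{c=1}^2\delta^c[B,X^c]-n\cD\Big\|_{L^2}\le Cn^{-1/2}.
\]
\end{prop}

The commutator terms are useful because of two identities. For every array $B$, every bounded measurable symmetric function $F$ of the eigenvalues and every trace polynomial $Q$,
\begin{gather}
\E\{F\,\delta^c[B,X^c]\}=0\qquad(c=1,2),\label{wardGL}\\
\E\Big\{FQ\sum_c\delta^c[B,X^c]\Big\}=0 .\label{wardU}
\end{gather}
It suffices to check them when $F$ is a smooth compactly supported function of the coefficients of the characteristic polynomial. Integrate by parts. The derivation $\sum_{p,q}[B,X^c]_{pq}\partial^c_{pq}$ annihilates these coefficients and their conjugates, which gives \eqref{wardGL}. The sum of the two derivations also annihilates every $t_w$, which gives \eqref{wardU}.

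\subsection{Traces}

Let $Z_w$ be the diagram with label $X^{c_1}_{12}X^{c_2}_{23}\cdots X^{c_\ell}_{\ell1}$, centered if $\ell=2$. Its graph is a cycle, an edge ($\ell=2$) or a loop ($\ell=1$).

\begin{lem}\label{lem:tr}
Let $Q$ be a trace polynomial.
\begin{enumerate}[label=(\roman*)]
\item $\cZ$ is closed under multiplication and contains $Q$. There is $m=m(Q)$ with $Q\cZ_{b+m}\subset\cZ_b$ for all $b$.
\item Modulo $n^{-1/2}\cZ$, the product $t_{w_1}\cdots t_{w_k}$ is the diagram of the disjoint union of the labels of $Z_{w_1},\dots,Z_{w_k}$, plus diagrams with fewer vertices.
\item $\E\{Q\cD\}=O(n^{-b/2})$ for $\cD\in\cZ_b$.
\item The $t_w$ converge in law to a Gaussian family whose distribution depends only on $\kappa$. It is nondegenerate once cyclic rotations of a word are identified. Denoting its expectation by $\E^\infty_\kappa$, we have
\[
\E\{Q\}=\E_\kappa^\infty\{Q\}+O(n^{-1/2}),\qquad \E_\kappa^\infty\{Q\}=\E_0^\infty\{Q\Lambda_\kappa\}.
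\]
Under $\E^\infty_\kappa$, the variables $\eta_1\sim N(0,1+\kappa)$ and $\eta_2\sim N(\kappa,2)$ are independent.
\end{enumerate}
\end{lem}

\begin{proof}
Multiply two diagrams and sort the terms according to which vertices coincide. On each common block, split the product into its mean and its centered part. Suppose that $k$ pairs of vertices coincide and that $k'$ of them lose all their blocks. Summing over the latter, we get $n^{-(k-k')/2}(1+O(1/n))$ times a diagram. Vertices outside these pairs keep their blocks. A term with $k'=k$ therefore pairs entire connected components. Thus $\cZ$ is closed under multiplication. Modulo $n^{-1/2}\cZ$, products are given by Wick's formula with connected components as factors. In particular, connected diagrams are asymptotically jointly Gaussian in the sense of moments.

Now write $n^{-\ell/2}\tr w$ as a sum over closed walks, and split the factor on each block in the same way. Consider a term in which $v$ visited vertices retain a centered block and $v'$ do not. It is $n^{(2v'+v-\ell)/2}(1+O(1/n))$ times a diagram on $v$ vertices. Every block at one of the $v'$ vertices is traversed at least twice.

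Let $v>0$. Choose a forest of $v'$ edges joining each of the $v'$ vertices to one of the other $v$, and remove two traversals of each of its edges. The remaining multigraph has $\ell-2v'$ traversals and even degrees. Each of the $v$ vertices has degree at least $2$ in it, and each of the $b$ branch vertices of the diagram has degree at least $4$. Hence
\begin{equation}\label{count}
\ell-2v'\ge v+b .
\end{equation}
If $\ell-2v'=v$, the walk is a cycle (possibly a doubled edge or a loop) with doubly traversed trees attached. By \eqref{cov}, such terms add up to $\sum_{w'}a_{ww'}Z_{w'}$. Here $a_{ww'}$ counts the choices of a subword $w'$ of $w$, together with non-crossing pairings as above inside each cyclic gap between its letters.

Let $v=0$. Doubly traversed trees give $n\nc(w)$, plus a constant independent of the law, plus $O(1/n)$. A closed walk on a tree traverses each edge an even number of times, so there is no term of order $n^{1/2}$. At order one, either every block is traversed exactly twice, or the walk covers a tree and traverses one edge four times. In the first case only \eqref{mom} matters. In the second case the mean exceeds its Gaussian value by $\kappa$ if the four letters alternate, and equals it otherwise. Altogether, modulo $n^{-1/2}\cZ$,
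\begin{equation}\label{trexp}
t_w=a_w+\sum_{w'}a_{ww'}\big(Z_{w'}+\kappa\,\one_{w'\text{ is alternating of length }4}\big),
\end{equation}
where $a_w$ and $a_{ww'}$ do not depend on the law. The only term with $|w'|\ge|w|$ is $w'=w$, with $a_{ww}=1$.

This proves (i) and (ii); in (i), $m$ is the largest number of vertices in a diagram of $Q$. By \eqref{count}, a diagram with $b$ branch vertices occurs in $t_w$ with a coefficient $O(n^{-b/2})$. Products preserve this property, since new branch vertices can appear only among the $k-k'$ vertices above. Orthogonality gives (iii).

Finally, by \eqref{cov}, the limit of $\E\{Z_w\overline{Z_{w'}}\}$ is the number of rotations taking $w$ to $w'$. The one exception is $Z_{XX^*}=Z_{X^*X}$, whose limiting variance is $1+\kappa$. Modulo $n^{-1/2}\cZ$, we have $\eta_1=Z_{XX^*}$ and $\eta_2=Z_{XX^*XX^*}+\kappa$. So, by \eqref{trexp}, $\kappa$ only changes the variance of $\eta_1$ and the mean of $\eta_2$, and these are independent of the remaining $Z_w$ in the limit. The density of this change is $\Lambda_\kappa$.
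\end{proof}

\subsection{Exchange rules}

For a block $e$, let $\alpha$ run over its coordinates, and let $\delta_\alpha$ be the corresponding operators.

\begin{lem}\label{lem:K}
There are linear operators $\sK_\alpha$ on the regular functions of a block such that
\[
\phi-\E\{\phi\}=\sum_\alpha\delta_\alpha\sK_\alpha\phi .
\]
They map bounded families to bounded families, uniformly in $s$. If $\phi$ is centered and orthogonal to the coordinates, then every $\sK_\alpha\phi$ is centered.
\end{lem}

\begin{proof}
Treating the entries of the block one after the other, we may assume that $\phi$ is a centered function of one entry $x\in\R^2$. Put $f=\phi e^{-V}$. We need a vector field $G$ with $-\dv G=f$ and $e^VG$ regular. The field $G_0(x)=x\int_1^\infty f(rx)\,r\,dr$ solves the equation for $x\ne0$. For large $|x|$ we have $V(rx)-V(x)\ge c(r-1)|x|$, so all derivatives of $e^VG_0$ grow at most polynomially. Cut $G_0$ off near the origin. It remains to solve the equation for a smooth function $f_1$ with zero integral, supported in a fixed disc. Let $\varrho\in C_c^\infty(\R)$ have integral one, and let $h(x_2)=\int f_1\,dx_1$. A compactly supported solution is
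\[
\Big(-\int_{-\infty}^{x_1}\big(f_1(y,x_2)-\varrho(y)h(x_2)\big)dy,\ \ -\varrho(x_1)\int_{-\infty}^{x_2}h(y)\,dy\Big).
\]
For the last assertion, multiply the identity by a coordinate and integrate by parts.
\end{proof}

Fix $\varepsilon_0\in(0,1]$; it will be chosen in Section \ref{sec:branch}. For a regular function of one block and $0\le k\le12$, put
\[
\|\phi\|_k^2=\|\phi\|_{L^2}^2+\varepsilon_0\sum_T\|T\phi\|_{L^2}^2 .
\]
Here $T$ runs over the nonempty products of at most $k$ operators, each of which is some $\delta_\alpha$, some $\sK_\alpha$, or multiplication by a coordinate of the block. Each of these operators is bounded from $\|\cdot\|_{k+1}$ to $\|\cdot\|_k$, and taking the mean is bounded in every norm. For labels on a graph we use the Hilbert tensor product of these norms over its blocks. For functions and arrays we add the squared norms of all components. Thus $\|\cdot\|_0$ is the $L^2$ norm, and elements of $\cZ$ are bounded in every $\|\cdot\|_k$. If the components of $A$ have order at most $v$, then
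\begin{equation}\label{divb}
\|\delta^cA\|_k\le Cv\|A\|_{k+1},
\end{equation}
because at most $2v^2$ components of $A$ contribute to a given graph.

A \emph{marked word} is a pair $u=(a|b)$ of possibly empty words in $X^1,X^2$. Its length is $|u|=|a|+|b|$. We regard words, and marked words, as orthonormal bases. Define linear maps
\begin{align*}
D^c(a|b)&=(aX^c|b)+\one_{a=a'X^{\bar c}}(a'|b)-(a|X^cb)-\one_{b=X^{\bar c}b'}(a|b'),\\
\pi^c(a|b)&=aX^{\bar c}b .
\end{align*}
Then $\|D^c\|\le4$, and for nonempty words
\begin{equation}\label{piD}
\sum_c\pi^cD^c(a|\emp)=a,\qquad \sum_c\pi^cD^c(\emp|b)=-b .
\end{equation}

For an array $A$ we define an array $u\#A$, linearly in $u$. Take a component $A_{pq,H}$. Attach to it a path of length $|a|$ from $q$ to a vertex $j$, and a path of length $|b|$ from a vertex $i$ to $p$. The $|u|$ new vertices are distinct and lie outside $H$ and $\{p,q\}$. A step from $r$ to $r'$ with letter $X^c$ carries the factor $X^c_{rr'}$. We add
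\[
n^{-|u|/2}\,b(i\to p)\,A_{pq,H}\,a(q\to j)
\]
to $(u\#A)_{ij}$, and sum over all choices. For fixed $u$, a component of $u\#A$ determines the two paths. Hence $\|u\#A\|_k\le C\|A\|_k$.

Let $p\ne q$. The first root $p$ is \emph{inert} if it is not a leaf of $H$, or if it is a leaf with neighbour $r$ and $X^c_{rp}A_{pq,H}$ has mean zero in the block $\{p,r\}$ for $c=1,2$. For the second root $q$ we use $X^c_{qr}$ instead. If $p=q$, the root is inert if it has positive degree. We say that $u=(a|b)$ \emph{fits} $A$ if every component satisfies the following conditions: $q$ is inert if $a=\emp$; $p$ is inert if $b=\emp$; and $|u|=1$ if $p=q$.

\begin{lem}\label{lem:comm}
Let $u$ fit $A$, and let the components of $A$ have order at most $v\le n^{1/4}$. Then
\[
n^{-1/2}[u\#A,X^c]=(D^cu)\#A+E,\qquad \|E\|_k\le Cvn^{-1/2}\|A\|_{k+1},
\]
with $C$ depending on $u$. The components of $E$ have order at most $v+|u|$. Each of their graphs contains a graph of $A$ with at most one block removed. If $A$ is a diagram array, so is $n^{1/2}E$.
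\end{lem}

\begin{proof}
Put $B=u\#A$. Consider a component $B_{ij,H}$ with vertex set $U$, roots included; note that $i\ne j$. In $n^{-1/2}BX^c$ it is multiplied by $X^c_{jl}$ and contributes to the entry $(i,l)$. The terms with $l\notin U$ give exactly $(aX^c|b)\#A$.

For $l\in U$, split the result into its mean and centered part in the block $\{j,l\}$. Consider first the mean part when $j$ is a leaf with neighbour $l$. If $a=\emp$, it vanishes by inertness. If $a\neq\emp$, it vanishes unless $a=a'X^{\bar c}$, by \eqref{cov}. In that case the sum over $j$ gives $(a'|b)\#A$, with a factor $1+O(v/n)$ on each component. We put the discrepancy into $E$.

All other terms also go into $E$. They still have the vertex set $U$, roots included, and only the block $\{j,l\}$ has been changed. Each component of $B$ produces $O(v)$ of them. Each resulting component comes from $O(v)$ components of $B$, since $j\in U$. This gives the norm bound. Since the vertex set is preserved, for diagram arrays the factor $n^{-1/2}$ remains in front. The product $X^cB$ is treated in the same way.
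\end{proof}

An \emph{exchange rule} for $c_0\in\{1,2\}$ is a pair $\beta^1,\beta^2$ of finite combinations of marked words such that
\begin{equation}\label{rule}
w^c:=\one_{c=c_0}(\emp|\emp)-D^c\beta^c\qquad\text{satisfy}\qquad \pi^1w^1+\pi^2w^2=0 .
\end{equation}
In particular, $w^c$ does not contain $(\emp|\emp)$. By \eqref{piD}, we have two \emph{short rules},
\[
\beta^1=\beta^2=(X^{\bar c_0}|\emp)\qquad\text{and}\qquad\beta^1=\beta^2=-(\emp|X^{\bar c_0}).
\]
They require only the first, respectively the second, root to be inert. For them $w^c$ consists of marked words of length two.

Suppose that all marked words of a rule fit $A$, and put $B^c=n^{-1/2}\beta^c\#A$. By Lemma \ref{lem:comm},
\[
[B^c,X^c]=\one_{c=c_0}A-w^c\#A+E^c .
\]
The graphs of $(w^c\#A)_{ij}$ do not contain the block $\{i,j\}$. So $\delta^c_{ij}$ acts on them as multiplication by $X^{\bar c}_{ji}+Y^{\bar c}_{ji}$. This joins the two paths into a single path from $q$ to $p$, which we call an \emph{ear}. The terms with $X^{\bar c}_{ji}$ depend on $(a|b)$ only through the word $aX^{\bar c}b$, so they cancel by \eqref{rule}. In the remaining terms write $Y^{\bar c}_{ji}=\sum_\alpha\delta_\alpha\sK_\alpha Y^{\bar c}_{ji}$, where each $\sK_\alpha Y^{\bar c}_{ji}$ is centered. We arrive at
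\begin{equation}\label{exch}
\delta^{c_0}A=\sum_c\delta^c[B^c,X^c]+\sum_c\delta^cA'^{\,c}-\sum_c\delta^cE^c .
\end{equation}
A component of $A'^{\,c}$ consists of a component of $A$ and an ear of length at least two. Its roots are the ends of one edge of the ear. This edge \emph{belongs to the graph} and carries a label $\sK_\alpha Y$. The other edges of the ear carry the letters of $w^1$ or $w^2$.

\subsection{Proof of Proposition \ref{pr:rep}}

Fix $b$. For $Z,Z'\in\cZ$ write $Z\sim Z'$ if, for some array $B$,
\[
Z-Z'\in\sum_c\delta^c[B,X^c]+\cZ_b+n^{-1/2}\cZ .
\]

\emph{Step 1. If $A$ is a diagram array and each of its components has an inert root, then $\delta^{c_0}A\sim0$.}
Split $A$ according to which root is inert, and apply \eqref{exch} with a short rule. Then $B^1=B^2$. At least one root of each component of $A'^{\,c}$ is an interior vertex of the ear. It has degree two, so it is inert. Apply a short rule again at this root. The new ear turns it into a branch vertex, and no block is lost in $A'^{\,c}$. After $b$ such repetitions the remaining divergence lies in $\cZ_b$.

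\medskip
\emph{Step 2. Every diagram is equivalent to a combination of disjoint unions of diagrams $Z_w$, with the same number of vertices.}
We treat one connected component $\Gamma$ at a time and carry the others along.

Suppose that $\Gamma$ is not a single edge. Then every block $e$ of $\Gamma$ has a vertex which is not a leaf. If the label on $e$ is orthogonal to the coordinates, it is a divergence of centered functions by Lemma \ref{lem:K}. The block $e$ then stays in the graph of the array, and Step 1 applies. So we may assume that the label is linear on each block. For the same reason we may replace $X$ by $S=X+Y$ on any block. If $\Gamma$ is a single loop, we are done.

Otherwise put a label $S=\delta_\alpha1$ on an edge $e$. The corresponding array has the graph $\Gamma\setminus\{e\}$. Step 1 applies unless both ends of $e$ are leaves of that graph. If this happens for all edges $e$, then $\Gamma$ is a cycle.

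On a cycle, regard the label $X^c_{qp}$ as directed from $q$ to $p$. If the directions are consistent, we have a word. If not, some vertex $p$ has two incoming labels $X^c_{qp}$ and $X^{c'}_{rp}$. Replace the first by $S^c_{qp}=\delta^{\bar c}_{pq}1$. The root $p$ is inert by the second equality in \eqref{cov}, and Step 1 applies.

It remains to consider a single edge $\{1,2\}$ with label $\phi$. Subtract from $\phi$ its orthogonal projection onto the centered words $X^c_{12}X^{c'}_{21}$. This projection is uniformly bounded, as $\kappa_s$ stays away from $-1$. Write the rest as $\sum_c(\delta^c_{12}f_c+\delta^c_{21}g_c)$. Orthogonality to the words means that
\[
\theta_{cc'}:=\E\{f_cX^{c'}_{21}\}=-\E\{g_{c'}X^c_{12}\}.
\]
Replace $f_c$ by $f_c-\sum_{c'}\theta_{cc'}\delta^{c'}_{21}1$ and $g_{c'}$ by $g_{c'}+\sum_c\theta_{cc'}\delta^c_{12}1$. The sum does not change, because the operators $\delta$ commute, and now both expectations vanish. So the first roots are inert, and Step 1 applies.

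\medskip
\emph{Step 3.} By Step 2, Lemma \ref{lem:tr}(ii) and induction on the number of vertices, every element of $\cZ$ is equivalent to a trace polynomial with bounded coefficients. Apply this to $n^{-1}\Psi$, and then twice more to the remainder in $n^{-1/2}\cZ$. We get
\[
\Psi=\mathcal Q_n+\sum_c\delta^c[B,X^c]+n\cD+n^{-1/2}Z,\qquad \cD\in\cZ_b,\quad Z\in\cZ .
\]
Here $\mathcal Q_n$ is a polynomial of bounded degree in a fixed finite set of the $t_w$.

Multiply by a fixed trace polynomial $Q$ and take the expectation. By \eqref{der}, \eqref{wardU} and Lemma \ref{lem:tr}(iii),
\[
\E\{Q\mathcal Q_n\}=\frac d{ds}\E_s\{Q\}+O(n^{-1/2}).
\]
The function $\E_s\{Q\}$ is a finite sum of powers of $n^{\pm1/2}$ whose coefficients are polynomials in the moments of $x$. So its expansion in Lemma \ref{lem:tr}(iv) may be differentiated in $s$, and
\[
\frac d{ds}\E_s\{Q\}=\E^\infty_{\kappa_s}\{Qr_s\}+O(n^{-1/2})=\E\{Qr_s\}+O(n^{-1/2}).
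\]
Thus $\mathcal Q_n-r_s$ has scalar product $O(n^{-1/2})$ with each trace monomial. It lies in a fixed finite-dimensional space spanned by such monomials. By Lemma \ref{lem:tr}(iv), their Gram matrix is uniformly positive definite for large $n$. Hence $\|\mathcal Q_n-r_s\|_{L^2}=O(n^{-1/2})$. \qed

\section{Diagrams with many branch vertices}\label{sec:branch}

So far we have used only rules with $\beta^1=\beta^2$, that is, only unitary invariance. The term $n\cD$ in Proposition \ref{pr:rep} is of order $n$. We now use \eqref{wardGL} to show that the eigenvalues do not see it.

\begin{prop}\label{pr:branch}
If $\cD\in\cZ_{16}$, then $\|\E\{\cD\mid\lambda\}\|_{L^2}\le Cn^{-2}\log^Cn$.
\end{prop}

The proof rests on the following statement about words. It does not involve $n$ or the law of the entries.

\begin{lem}\label{lem:small}
For every $\varepsilon>0$ and $c_0\in\{1,2\}$ there is an exchange rule with $\|w^1\|,\|w^2\|\le\varepsilon$.
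\end{lem}

\begin{proof}
By symmetry let $c_0=1$. It suffices to find a finite combination $\beta$ of marked words such that
\begin{equation}\label{goal}
W=(\emp|\emp)-D^1\beta\qquad\text{satisfies}\qquad \|W\|\le\varepsilon/5,\quad\|\pi^1W\|\le\varepsilon/5 .
\end{equation}
Indeed, put $\beta^c=\one_{c=1}\beta+(\pi^1W|\emp)$. Then \eqref{rule} follows from \eqref{piD}, and $\|w^c\|\le\varepsilon$ because $\|D^c\|\le4$.

\emph{The algebra.} On the Hilbert space spanned by words, let $y$ be the operator $a\mapsto X^1a+\one_{a=X^2a'}\,a'$. Its adjoint is given by the same formula with the letters exchanged. This is the Fock space model of a circular element; see \cite{MS}. The vacuum state $\tau$ is a faithful trace on the von Neumann algebra generated by $y$, and $\|y\|=2$. The $*$-distribution of $y$ is invariant under $y\mapsto e^{i\theta}y$. Also $y$ is injective, since $y^*y$ has the Marchenko--Pastur law with no atom. Applying polynomials in $y,y^*$ to the empty word identifies their algebra $\cP$ with the finite combinations of words.

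In $(a|b)$ we write $a$ backwards. Then combinations of marked words become elements of $\cP\otimes\cP$, and $D^1$ becomes left multiplication by
\[
d=y\otimes1-1\otimes y .
\]
We also write $\tau$ for the trace on tensor powers.

Let $\bd:\cP\to\cP\otimes\cP$ be the derivation with $\bd y=0$ and $\bd y^*=1\otimes1$. By induction on the length, $\bd$ sends a word to the sum over all ways of deleting a letter $X^2$ and cutting the word there. Two facts follow. First, $\tau(yP)=\tau(\bd P)$, as both sides equal the coefficient of the word $X^2$ in $P$. Second, $\|\bd P\|^2$ is the sum of the squared moduli of the coefficients of $P$, each multiplied by the number of letters $X^2$ in its word.

Let $\bd_1,\bd_2$ denote $\bd$ acting on the two factors of $\cP\otimes\cP$. The number of preimages of a word under $\pi^1$ is the number of its letters $X^2$. So the Cauchy--Schwarz inequality gives
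\begin{equation}\label{piW}
\|\pi^1W\|^2\le\|W\|^2+\|\bd_1W\|^2+\|\bd_2W\|^2 .
\end{equation}

\emph{A uniform bound.} For $\mu>0$ put
\[
R=(d^*d+\mu)^{-1},\qquad R'=(dd^*+\mu)^{-1},\qquad W_\mu=1-d\,(d^*R')=\mu R' .
\]
The Neumann series of $R'$ in powers of $16-dd^*$ converges geometrically in operator norm. It still converges after applying $\bd_1$ or $\bd_2$ term by term. Hence we may compute with $R'$ as with a polynomial, and $W_\mu$ is a limit of polynomials $1-d\beta$ together with both derivatives.

For $P$ in the tensor square, let $P_L$ and $P_R$ be its copies in the factors $(1,3)$ and $(2,3)$ of the tensor cube. Then $\bd_1(PP')=(\bd_1P)P'_R+P_L\bd_1P'$. Moreover $\bd_1d=0$ and $\bd_1d^*=1$. Therefore
\[
\bd_1R'=-(R'd)_LR'_R,\qquad \bd_1(d^*R')=(1-d^*R'd)_LR'_R=\mu R_LR'_R .
\]
We have $d^*R'^2d\le R$ and $\mu R'^2\le R'$. The trace of a product of two positive operators is monotone in each of them. Thus
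\[
\|\bd_1W_\mu\|^2=\mu^2\,\tau\big((d^*R'^2d)_L(R'^2)_R\big)\le\mu\,\tau(R_LR'_R)=\tau\big(\bd_1(d^*R')\big)=\tau\big((y\otimes1)d^*R'\big).
\]
The same computation in the second factor, where $\bd_2d^*=-1$, gives $\|\bd_2W_\mu\|^2\le-\tau((1\otimes y)d^*R')$. Adding, we obtain
\begin{equation}\label{key}
\|\bd_1W_\mu\|^2+\|\bd_2W_\mu\|^2\le\tau(dd^*R')\le1\qquad\text{for all }\mu>0 .
\end{equation}

\emph{The limit $\mu\to0$.} The quantity $\|W_\mu\|^2$ tends to the trace of the kernel projection of $d^*$, which equals that of $d$. We claim that it is zero. The operators $d_\theta=y\otimes1-e^{i\theta}\,1\otimes y$ commute, and their kernel projections $e_\theta$ all have the same trace. Take distinct angles $\theta_1,\dots,\theta_m\in[0,2\pi)$. The product $\prod_{j\ne k}d_{\theta_j}$ vanishes on the range of $\bigvee_{j\ne k}e_{\theta_j}$. On the range of $e_{\theta_k}$ it is a nonzero multiple of the injective operator $1\otimes y^{m-1}$. So these two ranges intersect trivially. By the identity $\tau(e\vee e')=\tau(e)+\tau(e')-\tau(e\wedge e')$ we get $m\,\tau(e_0)\le1$. As $m$ is arbitrary, $\tau(e_0)=0$.

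By \eqref{piW} and \eqref{key}, there is a sequence of polynomials $W^{(m)}=1-d\beta^{(m)}$ with $\|W^{(m)}\|\to0$ and $\|\pi^1W^{(m)}\|\le2$. Each coefficient of $\pi^1W^{(m)}$ is a fixed finite sum of coefficients of $W^{(m)}$. Hence $\pi^1W^{(m)}\to0$ weakly. By Mazur's lemma, some convex combination of the $W^{(m)}$ satisfies \eqref{goal}.
\end{proof}

\subsection{Proof of Proposition \ref{pr:branch}}

Call an array \emph{generic} if in each component the roots are distinct and both have degree at least two. Every marked word fits a generic array. If $A$ is generic, so are the arrays $A'^{\,c}$ in \eqref{exch}.

\emph{Contraction.} Let $A^1,A^2$ be generic. Apply to $A^{c_0}$ the rule of Lemma \ref{lem:small}, and let $A'^{\,1},A'^{\,2}$ be the sums of the resulting arrays over $c_0$. We claim that $\varepsilon$ and $\varepsilon_0$ can be chosen so that, for all $k\le12$,
\begin{equation}\label{contr}
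\|A'^{\,1}\|_k+\|A'^{\,2}\|_k\le\tfrac12\big(\|A^1\|_k+\|A^2\|_k\big).
\end{equation}
Consider a component of $A'^{\,c}$. The interior vertices of its ear have degree two, while the old roots now have degree at least three. So the ear is the maximal path through the root edge with interior vertices of degree two. Consequently the component determines the old component, the new vertices and the lengths $|a|,|b|$, up to the direction of the ear and two indices in $\{1,2\}$. These give at most eight possibilities.

There are at most $n^{|u|}$ choices of the new vertices, which is compensated by the factor $n^{-|u|/2}$ in $u\#A$. The label on the root edge has norm at most $C$, uniformly in $\varepsilon_0\le1$. On each other edge of the ear, the two letters are orthonormal in $L^2$. Their Gram matrix for $\|\cdot\|_k$ is thus at most $1+C\varepsilon_0$. Let $\ell$ be the largest length of a marked word in $w^1,w^2$. Then the left side of \eqref{contr} is at most
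\[
C_0\,\varepsilon\,(1+C\varepsilon_0)^{\ell/2}\big(\|A^1\|_k+\|A^2\|_k\big),
\]
where $C_0$ and $C$ do not depend on the rule. Take $\varepsilon=1/(4C_0)$, which fixes the rule and $\ell$. Then take $\varepsilon_0$ so small that $(1+C\varepsilon_0)^{\ell/2}\le2$. This proves \eqref{contr}.

\emph{One round.} Let $Z$ be a regular function whose graphs have at most $C\log^2n$ vertices and at least $b\ge1$ branch vertices. We construct $Z'$ such that
\begin{equation}\label{round}
\E\{Z\mid\lambda\}=\E\{Z'\mid\lambda\},\qquad \|Z'\|_k\le Cn^{-1/2}\log^Cn\,\|Z\|_{k+3},
\end{equation}
and the graphs of $Z'$ have at most $C'\log^2n$ vertices and at least $b-4$ branch vertices.

In each graph of $Z$ choose a branch vertex $p$ and an edge $e$ containing it. Apply Lemma \ref{lem:K} on $e$. This writes $Z$ as a sum of divergences of arrays with $\|\cdot\|_{k+2}$ norm at most $C\|Z\|_{k+3}$. The edge $e$ may be absent from their graphs, so at most two branch vertices are lost. The root $p$ has degree at least two and is inert.

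Apply \eqref{exch} with a short rule at $p$. Each new root is either $p$ or an interior vertex of the ear, so the resulting arrays are generic. Their norms are at most $C\log^Cn\,\|Z\|_{k+3}$. Now apply \eqref{exch} with the rule of Lemma \ref{lem:small}, $\lceil\log^2n\rceil$ times in succession. Each application adds a bounded number of vertices.

By \eqref{wardGL}, every term $\delta^c[B^c,X^c]$ has zero conditional expectation. Let $Z'$ be the sum of all the terms $-\delta^cE^c$ and of the divergences of the last pair of generic arrays. The bound in \eqref{round} follows from \eqref{contr}, Lemma \ref{lem:comm} and \eqref{divb}. Attaching ears destroys no branch vertices, and passing to $E^c$ destroys at most two.

Finally, start from $\cD\in\cZ_{16}$, which is bounded in $\|\cdot\|_{12}$, and make four rounds. The result has the same conditional expectation as $\cD$, and its $L^2$ norm is at most $Cn^{-2}\log^Cn$. \qed

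\section{Asymptotic analysis}\label{sec:as}

\subsection{Gaussian case}

We compute the conditional expectation of $\Lambda_\kappa$ given the spectrum in the Ginibre ensemble. Two classical facts are used; see \cite{Gi,Ko,HKPV}.
\begin{enumerate}[label=(\alph*)]
\item The numbers $n|\lambda_j|^2$, as an unordered set, are distributed as independent Gamma variables with parameters $1,\dots,n$.
\item Given the eigenvalues in any order, $X$ is unitarily conjugate to $\sqrt n\diag(\lambda)+T$, where $T$ is strictly upper triangular with independent standard complex Gaussian entries.
\end{enumerate}

\begin{lem}\label{lem:gin}
In the Ginibre ensemble, $(\eta_1,\eta_2,L_1,L_2)$ converges to a centered Gaussian vector. Denote its expectation by $\E_0^\infty$. For every bounded continuous $h$,
\[
\E\{h(\eta_1,\eta_2)\mid\lambda\}-h^\sharp(L_1,L_2)\to0\quad\text{in }L^1,\qquad\text{where } h^\sharp=\E_0^\infty\{h\mid L_1,L_2\}.
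\]
Moreover, $\E_0^\infty\{\Lambda_\kappa\mid L_1,L_2\}=\sg_\kappa$.
\end{lem}

\begin{proof}
By (a), $(L_1,L_2)$ is centered and asymptotically Gaussian, with variances $\frac12$ and $1$ and covariance $\frac23$. By (b),
\[
\E\{\tr(XX^*)^2\mid\lambda\}=n^2\sum_j|\lambda_j|^4+2n(n-1)\sum_j|\lambda_j|^2+\mathrm{const}.
\]
Since $\eta_1$ and $\eta_2$ are centered, it follows that
\begin{equation}\label{cmean}
\E\{\eta_1\mid\lambda\}=L_1,\qquad \E\{\eta_2\mid\lambda\}=L_2-(2+2/n)L_1 .
\end{equation}

By (b), a conditional cumulant of order $k\ge2$ of $\eta_1,\eta_2$ is a finite sum over connected Wick pairings of the letters $T,T^*$ in $k$ traces. By Euler's formula, a pairing with $m$ pairs has at most $m+2-k$ free indices. It contributes $n^{-m}$ times a sum over these indices of a monomial in $\lambda_j,\bar\lambda_j$, subject to inequalities between the indices. The averages $n^{-1}\sum_j|\lambda_j|^l$ have bounded moments by (a). So the cumulants of order $k\ge3$ tend to zero in probability.

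The cumulants of order two do not depend on the order of the eigenvalues. Averaging over all orders turns them into $U$-statistics of the eigenvalues with polynomial kernels, up to $o(1)$. By the circular law and the same moment bounds, these converge in probability to constants. Hence the conditional law of $\eta-\E\{\eta\mid\lambda\}$ converges in probability to a fixed Gaussian law. This proves the first two assertions.

Put $\xi=3L_2-4L_1$. In the limit, $\xi$ has variance one and is independent of $L_1$. By \eqref{cmean}, the covariances of $L_1$ with $\eta_1,\eta_2$ are $\frac12,-\frac13$, and those of $\xi$ are $0,\frac13$. So
\[
(L_1,\xi)=\big(\tfrac12\eta_1-\tfrac16\eta_2,\ \tfrac16\eta_2\big)+\text{a Gaussian vector independent of }(\eta_1,\eta_2).
\]
The density $\Lambda_\kappa$ adds $\kappa$ to the variance of $\eta_1$ and to the mean of $\eta_2$. After reweighting, $L_1\sim N(-\frac\kappa6,\frac12+\frac\kappa4)$ and $\xi\sim N(\frac\kappa6,1)$ are therefore independent. The ratio of this law to the original one is \eqref{gdef}.
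\end{proof}

\subsection{General case}

Let $Q$ be a trace polynomial, and let $F$ be a measurable symmetric function of the eigenvalues with $|F|\le1$. Apply Proposition \ref{pr:rep} with $b=16+m(Q)$. The commutator term disappears by \eqref{wardU}. By Lemma \ref{lem:tr}(i) we have $Q\cD\in\cZ_{16}$, so Proposition \ref{pr:branch} applies to it. Consequently,
\begin{equation}\label{main}
\big|\E_s\{FQ(\Psi-r_s)\}\big|\le C_Q\,n^{-1/2},
\end{equation}
uniformly in $F$ and $s$.

\begin{proof}[Proof of Theorem \ref{th1}]
(ii) Choose a path with constant $\kappa_s$, so that $r_s=0$. By \eqref{der} and \eqref{main} with $Q=1$, we have $|\frac d{ds}\E_s\{F\}|\le Cn^{-1/2}$. Integrate in $s$ and take the supremum over $F$.

(i) Choose a path from the Gaussian law ($s=0$) to the given one ($s=1$). Let $\phi:\R^2\to[0,1]$ be continuous with compact support. Consider the functions $\Phi_s=\phi\Lambda_\kappa/\Lambda_{\kappa_s}$ of $(\eta_1,\eta_2)$. They satisfy
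\[
\partial_s\Phi_s+r_s\Phi_s=0,\qquad \Phi_0=\phi\Lambda_\kappa,\qquad \Phi_1=\phi .
\]
Let $\mathcal N$ be a Gaussian measure on $\R^2$ with respect to which the limiting laws of $(\eta_1,\eta_2)$ have uniformly bounded densities for all $s$. Polynomials are dense in $L^2(\mathcal N)$. So for $\varepsilon>0$ there is a piecewise linear path $Q_s$ of polynomials of bounded degree with
\[
\sup_s\|Q_s-\Phi_s\|_{L^2(\mathcal N)}+\int_0^1\|\partial_sQ_s-\partial_s\Phi_s\|_{L^2(\mathcal N)}\,ds\le\varepsilon .
\]
By \eqref{der} and \eqref{main},
\[
\big|\E_1\{FQ_1\}-\E_0\{FQ_0\}\big|\le\int_0^1\E_s\{|\partial_sQ_s+r_sQ_s|\}\,ds+O(n^{-1/2}).
\]
By Lemma \ref{lem:tr}(iv), the upper limit of the right side is at most $C\varepsilon$. The same is true of $\E_1\{|Q_1-\Phi_1|\}$ and $\E_0\{|Q_0-\Phi_0|\}$. Since $\varepsilon$ is arbitrary,
\[
\sup_{|F|\le1}\big|\E_1\{F\phi\}-\E_0\{F\phi\Lambda_\kappa\}\big|\to0 .
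\]

Put $h=(\phi\Lambda_\kappa)^\sharp$ and $\gamma=1-\E_\kappa^\infty\{\phi\}$. The last relation and Lemma \ref{lem:gin} give
\[
\limsup_{n\to\infty}\int|\spp_n-h\,\spp_n^G|\le\gamma .
\]
The function $h$ is bounded and continuous, $h\le\sg_\kappa$, and $\E_0^\infty\{\sg_\kappa-h\}=\gamma$. Therefore
\[
\limsup_{n\to\infty}\int\big|\spp_n-\min\{\sg_\kappa,K\}\,\spp_n^G\big|\le2\gamma+\E_0^\infty\{(\sg_\kappa-K)_+\}.
\]
Let $\phi$ increase to $1$, and then let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $x=\sqrt{1-\sigma^2}\,a+\sigma g$, where $a$ is uniform on $\{\pm1,\pm i\}$ and $g$ is an independent standard complex Gaussian. This law is admissible. Let $\mathcal E_n$ be the set of matrices within Hilbert--Schmidt distance $2\sigma n$ of some $\sqrt{1-\sigma^2}\,UAU^*$, where $U$ is unitary and $A$ has entries in $\{\pm1,\pm i\}$. By the law of large numbers, $X\in\mathcal E_n$ with probability tending to one.

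Writing $U=e^{iH}$ with $\|H\|\le\pi$, we obtain a $\sigma$-net of the unitary group in operator norm with at most $(1+2\pi/\sigma)^{n^2}$ points. So $\mathcal E_n$ is covered by $4^{n^2}(1+2\pi/\sigma)^{n^2}$ Hilbert--Schmidt balls of radius $4\sigma n$. Each of them has Ginibre probability at most $(4\sigma n)^{2n^2}/(n^2)!\le(16e\sigma^2)^{n^2}$. The total is at most $(C\sigma)^{n^2}$, which tends to zero if $\sigma$ is small.
\end{proof}

\end{document}
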